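\documentclass[a4paper,12pt]{article}
\title{{\bf Interpolation and normal bundles of curves on rationally connected manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
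\DeclareMathOperator{\rk}{rk}

\begin{document}
\maketitle

\begin{abstract}
A dimension count predicts how many general points of a projective manifold
lie on a curve of given genus and class. We decide when this prediction is
correct on a complex rationally connected manifold, for curves of fixed genus
and large classes inside the cone of free rational curves, apart from one
borderline case. The answer is a slope inequality for the tangent bundle.
When it holds, the normal bundle is a general vector bundle up to twist, so it
is balanced in genus zero and stable in genus at least two. The result applies
to every Fano manifold of Picard number one with semistable tangent bundle,
with an explicit degree bound for homogeneous spaces.
\end{abstract}

\section{Introduction}
We ask when curves of fixed genus and large degree on a projective manifold
pass through as many general points as a dimension count allows. For
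Brill--Noether curves in projective space, this interpolation problem was solved
by Larson and Vogt~\cite{LV}. Partial answers are known for Fano threefolds,
hypersurfaces and Grassmannians. Here we treat all rationally connected
manifolds at once. The answer is governed by one inequality on the slopes of
subsheaves of the tangent bundle. To prove this, we let the curve acquire cusps
and take the limit of its conormal bundle in a Quot scheme. The limit is an
elementary modification whose direction at each cusp can be chosen freely. This
freedom converts an approximate statement about the normal bundle into an exact
one.

\subsection{Interpolation and normal bundles}
Throughout, $X$ is a smooth complex projective variety of dimension $n\ge 3$,
and curve classes are numerical classes. Curves of genus $g$ and class $\alpha$
are expected to depend on $-K_X\cdot\alpha+(n-3)(1-g)$ parameters, and a point
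imposes $n-1$ conditions. The expected number of general points on such a curve
is therefore
\begin{align*}
s_g(\alpha)=\left\lfloor \frac{-K_X\cdot \alpha+(n-3)(1-g)}{n-1}\right\rfloor .
\end{align*}
There are two closely related questions.
\begin{itemize}
\item {\bf Interpolation:} Is there a family of maps of class $\alpha$ from
smooth curves of genus $g$ whose members pass through $s_g(\alpha)$ general
points? If so, we say that $\alpha$ \textit{interpolates in genus $g$}.
\item {\bf Normal bundles:} Is the normal bundle of a general curve balanced
for $g=0$, and stable for $g\ge 2$? A bundle $\bigoplus \oO_{\PP^1}(b_i)$ is
\textit{balanced} if $|b_i-b_j|\le 1$ for all $i,j$.
\end{itemize}
A subsheaf of $T_X$ of large slope obstructs both. We measure this by
\begin{align*}
\mu^+_{\alpha}(T_X)=\sup_{0\neq \fF\subset T_X}\frac{c_1(\fF)\cdot\alpha}{\rk \fF}.
\end{align*}

\subsection{Curves with general normal bundles}
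Let $C$ be a smooth projective curve of genus $g$. Roughly speaking, a component
of $\Mor(C,X)$ has \textit{general normal bundle} if the normal bundles of its
members, twisted by $\Pic^0(C)$, dominate the moduli stack of vector bundles on
$C$. (See Definition~\ref{def:general}.) This property answers both questions
above affirmatively. (See Lemma~\ref{lem:conseq}.)

Let $S(X)$ be the set of classes of free rational curves on $X$. Our main
result is the following. (cf.~Section~\ref{sec:RC}.)

\begin{thm}\label{thm:main}
Let $X$ be rationally connected and $C$ any smooth projective curve of genus $g$.

(i) There are a class $\beta_0\in S(X)$ and a constant $c$ with the following
property. If $\beta\in S(X)$ satisfies
\begin{align*}
\mu^+_{\beta}(T_X)\le \frac{-K_X\cdot\beta}{n-1}-c,
\end{align*}
then $\Mor(C,X)$ has a component of class $\beta+\beta_0$ with general normal
bundle. In particular $\beta+\beta_0$ interpolates in genus $g$.

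(ii) If a class $\alpha$ with $s_g(\alpha)\ge 1$ interpolates in genus $g$, then
\begin{align*}
\mu^+_{\alpha}(T_X)\le \frac{-K_X\cdot\alpha}{n-1}+n(g+1)+1.
\end{align*}
\end{thm}

Along a ray the two parts match. Let $\Lambda$ be the lattice generated by $S(X)$.

\begin{cor}\label{cor:ray}
Let $X$ and $C$ be as above. Take $\beta,\gamma\in\Lambda$, with $\beta$ in the
interior of the cone spanned by $S(X)$. For all $m\gg 0$ the following hold.

(i) If $\mu^+_{\beta}(T_X)<-K_X\cdot\beta/(n-1)$, then $\Mor(C,X)$ has a
component of class $m\beta+\gamma$ with general normal bundle, and
$m\beta+\gamma$ interpolates in genus $g$.

(ii) If $\mu^+_{\beta}(T_X)>-K_X\cdot\beta/(n-1)$, then $m\beta+\gamma$ does not
interpolate in genus $g$.
\end{cor}

One step of the proof applies to every family of very free rational curves, in
every degree. (cf.~Subsection~\ref{subsec:00}.)

\begin{thm}\label{thm:two}
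Let $f\colon\PP^1\to X$ be a general member of a component of $\Mor(\PP^1,X)$
containing a very free curve. Write $f^{\ast}T_X=\bigoplus\oO(a_i)$, and write
its normal bundle as $\bigoplus\oO(b_j)$. Then
\begin{align*}
b_{\max}\le \max\{a_{\max},\, b_{\min}+2\}.
\end{align*}
In particular $b_{\max}-b_{\min}\le\max\{2,\,a_{\max}-a_{\min}\}$.
\end{thm}

\subsection{Curves on Fano manifolds}
If $T_X$ is semistable with respect to $\beta$, then
$\mu^+_{\beta}(T_X)=-K_X\cdot\beta/n$, so the inequality in
Corollary~\ref{cor:ray}~(i) holds. In Section~\ref{sec:Fano} we deduce the
following.

\begin{thm}\label{thm:Fano}
Let $X$ be a Fano manifold of Picard number one and $C$ any smooth projective
curve of genus $g$.

(i) If $T_X$ is semistable, for example if $X$ is K\"ahler--Einstein, then every
class in $\Lambda$ of sufficiently large degree is the class of a component of
$\Mor(C,X)$ with general normal bundle.

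(ii) If $X=G/P$, then this holds for every integral class $\alpha$ with
\begin{align*}
-K_X\cdot\alpha\ge 4(10g+1)n^5 .
\end{align*}
\end{thm}

For $X=G/P$ the space of rational curves of a given class is
irreducible~\cite{KP}. So in this range a general rational curve has balanced
normal bundle.

Our results produce one component in each class. They do not cover small
degrees or the case of equality in Corollary~\ref{cor:ray}.

\subsection{Relation to other works}
A general nondegenerate rational curve in $\PP^n$ has balanced normal bundle by
Sacchiero~\cite{Sac} and Ran~\cite{Ran1}. Interpolation in $\PP^n$ was settled
by Atanasov--Larson--Yang~\cite{ALY} for nonspecial curves and by
Larson--Vogt~\cite{LV} for Brill--Noether curves. Stability of the normal bundle
is studied in~\cite{CLV1}, \cite{CS}. These works give far better degree ranges
on $\PP^n$ than ours.

For other targets, Coskun--Riedl~\cite{CR} and Ran~\cite{Ran2} construct curves
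with the interpolation property on general Fano complete intersections and
hypersurfaces in various degrees. Shen~\cite{Shen} shows that on Fano threefolds
of Picard number one, all families of very free rational curves have balanced
normal bundle, except for conics in $\PP^3$.
Coskun--Larson--Vogt~\cite{CLV2} prove that $b_{\max}-b_{\min}\le 2$ for a
general rational curve in a Grassmannian, and they find degrees where the normal
bundle is not balanced. Since $a_{\max}-a_{\min}\le 2$ there,
Theorem~\ref{thm:two} recovers their bound for very free curves over $\CC$.
Theorem~\ref{thm:Fano} shows that each Grassmannian has only finitely many
exceptional degrees. We are not aware of an earlier result on these questions
for arbitrary rationally connected targets.

Several of our tools are known. Differentiating a Harder--Narasimhan filtration
is the method of Grauert--M\"ulich. Patel--Riedl--Tseng~\cite{PRT} and
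Lehmann--Riedl~\cite{LR} apply it to restrictions of bundles on $X$, and
Lemma~\ref{lem:GM} is a form of their result. A normal bundle is not such a
restriction, and Section~\ref{sec:HN} adapts the method to it. Improving a
normal bundle by elementary modifications goes back to
Hartshorne--Hirschowitz~\cite{HH} and Graber--Harris--Starr~\cite{GHS}. Their
modifications come from attached curves, whereas ours come from cusps and leave
the curve class unchanged. At a cusp the Gauss map forms a bubble, which we
record as torsion in a quotient sheaf, as in Popa--Roth's comparison of stable
maps and Quot schemes~\cite{PR}. Section~\ref{sec:RC} uses Koll\'ar's families
with irreducible evaluation fibers~\cite{Ko2}, \cite{Ko3} and the usual
smoothing of combs~\cite{Ko1}.

\section{Maps with cusps}
In this section we define general normal bundles and the moduli spaces of maps
with cusps. We then state the criterion on which the paper rests.

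\subsection{Definition of general normal bundles}
Let $C$ be a smooth projective curve of genus $g$ with canonical bundle $K$. For
a vector bundle $E$ on $C$, let $\mu(E)$ be its slope, and let $\mu^+(E)$ and
$\mu^-(E)$ be its largest and smallest Harder--Narasimhan slopes. Put
\begin{align*}
\Delta(E)=\mu^+(E)-\mu^-(E).
\end{align*}
We use the following standard facts. (cf.~\cite{HL}.)
\begin{itemize}
\item A nonzero map $E\to E'$ implies $\mu^-(E)\le\mu^+(E')$. Hence $H^1(E)=0$
if $\mu^-(E)>2g-2$, and $E$ is globally generated if $\mu^-(E)>2g-1$.
\item In a family, $\mu^+$ is upper semicontinuous and $\mu^-$ is lower
semicontinuous. Over a dense open subset of an integral base, the
Harder--Narasimhan filtrations form a filtration by subbundles.
\item By Riemann--Roch, $E$ has a line subbundle of degree at least $\mu(E)-g$,
and a quotient line bundle of degree at most $\mu(E)+g$.
\item The stack $\Bun_{r,e}(C)$ of bundles of rank $r$ and degree $e$ is smooth
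and irreducible.
\end{itemize}

For a nonconstant map $f\colon C\to X$, let $R_f$ be the divisor of zeros of
$df$. The \textit{normal bundle} $N_f$ is the vector bundle defined by
\begin{align}\label{normal}
0\to T_C(R_f)\to f^{\ast}T_X\to N_f\to 0 .
\end{align}
A nonconstant map $h\colon \PP^1\to X$ is \textit{free} if
$\mu^-(h^{\ast}T_X)\ge 0$, and \textit{very free} if $\mu^-(h^{\ast}T_X)\ge 1$.

\begin{defi}\label{def:general}
Let $M$ be an irreducible component of $\Mor(C,X)$ of class $\alpha$, and put
$e=-K_X\cdot\alpha+2g-2$. We say that $M$ has \textit{general normal bundle} if
the following conditions hold.
\begin{itemize}
\item A general $f\in M$ is an embedding with $\mu^-(f^{\ast}T_X)\ge 2g$.
\item Every nonempty open substack of $\Bun_{n-1,e}(C)$ contains $N_f\otimes L$
for some immersion $f\in M$ and some $L\in\Pic^0(C)$.
\end{itemize}
\end{defi}

By irreducibility, the second condition then holds for a general pair $(f,L)$.

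\begin{lem}\label{lem:conseq}
Suppose that $M$ has general normal bundle. For a general $f\in M$, the bundle
$N_f$ is balanced if $g=0$, semistable if $g=1$ and stable if $g\ge 2$. Moreover
$\alpha$ interpolates in genus $g$.
\end{lem}
\begin{proof}
The properties in the first assertion define nonempty open substacks and are
unchanged by twisting.

Put $s=s_g(\alpha)=\lfloor\chi(N_f)/(n-1)\rfloor$. Since $\mu(N_f)\ge 2g$, we
have $s\ge g$. A twist of $N_f$ by a line bundle of degree $-s$ has nonnegative
Euler characteristic. Some bundle of that rank and degree has $H^1=0$, namely a
sum of general line bundles of degrees at least $g-1$. Hence
$H^1(N_f\otimes L')=0$ for general $f\in M$ and $L'\in\Pic^{-s}(C)$.

As $s\ge g$, we may take $L'=\oO_C(-q_1-\cdots-q_s)$ for general points $q_i$.
Then the Hilbert scheme of $X$ is smooth at $f(C)$, and
$H^0(N_f)\to\bigoplus N_f|_{q_i}$ is surjective. So the evaluation map from
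curves with $s$ marked points to $X^s$ has surjective differential, and is
dominant.
\end{proof}

\subsection{Moduli spaces of maps with cusps}
\begin{defi}
For $k\ge 0$, let $M_k\subset\Mor(C,X)\times C^k$ be the locally closed subscheme
of data $(f,p_1,\dots,p_k)$ such that the $p_i$ are distinct, $df(p_i)=0$ for all
$i$, and
\begin{align}\label{free}
\mu^-(f^{\ast}T_X)\ge 3k+4g+1 .
\end{align}
We write $R=p_1+\cdots+p_k$ and $E=f^{\ast}T_X$.
\end{defi}

If $R_f=R$, let $E^{\flat}\subset E(-R)$ be the preimage of
$N_f(-2R)\subset N_f(-R)$. It contains $E(-2R)$, and (\ref{normal}) gives an exact
sequence
\begin{align}\label{flat}
0\to T_C\to E^{\flat}\to N_f(-2R)\to 0 .
\end{align}
It will be important that the kernel does not depend on $k$. This is the reason
for letting the points $p_i$ move.

\begin{lem}\label{lem:Mk}
The scheme $M_k$ is smooth, and $R_f=R$ on a dense open subset. At a point $w$ of
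this subset, the projection $T_wM_k\to H^0(E)$ is injective and its image
contains $H^0(E^{\flat})$.
\end{lem}
\begin{proof}
By (\ref{free}), for every $q\in C$ we have
\begin{align}\label{vanish}
H^1(E(-3R))=H^1(E(-2R-2q))=0 .
\end{align}
In particular $\Mor(C,X)$ is smooth at $f$ with tangent space $H^0(E)$. In local
coordinates, the linearization of the equations $df(p_i)=0$ is
\begin{align}\label{linearize}
\xi'(p_i)+\tau_i f''(p_i)=0,\qquad \xi\in H^0(E),\quad \tau_i\in T_{p_i}C .
\end{align}
Since $H^0(E)\to E|_{2R}$ is surjective, these equations are independent. So
$M_k$ is smooth, and its tangent space contains $H^0(E(-2R))$.

Using these tangent vectors and (\ref{vanish}), we see in the same way that the
locus $f''(p_i)=0$ has codimension $n$ in $M_k$. Likewise the locus $df(q)=0$,
$q\notin R$, has codimension $n$ in $M_k\times C$. Hence $R_f=R$ on a dense open
subset.

On this subset $f''(p_i)$ spans the fiber of $T_C(R)\subset E$ at $p_i$, so
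$\xi$ determines $\tau_i$ in (\ref{linearize}). A section $\xi$ of $E^{\flat}$
satisfies $\xi(p_i)=0$ and $\xi'(p_i)\in\CC f''(p_i)$. So (\ref{linearize}) has a
solution for this $\xi$.
\end{proof}

\subsection{A criterion for general normal bundles}
The following theorem involves only the slopes of $f^{\ast}T_X$.

\begin{thm}\label{thm:crit}
Put $k=(n-1)^2(10g+1)$. Suppose that $(f,p_1,\dots,p_k)\in M_k$ satisfies
\begin{align}\label{slope}
\mu^+(f^{\ast}T_X)\le\frac{\deg f^{\ast}T_X}{n-1}-2k-5g .
\end{align}
Then the unique component of $\Mor(C,X)$ containing $f$ has general normal
bundle.
\end{thm}

We prove it in Section~\ref{sec:proof}, after bounding the instability of $N_f$
on $M_k$ in Section~\ref{sec:HN}.

\begin{exam}
Let $h$ be a very free rational curve with $h^{\ast}T_X=\bigoplus\oO(a_i)$ and
$(n-1)a_{\max}<\sum a_i$. Let $\phi\colon C\to\PP^1$ be a simply branched cover
of large degree. Then $f=h\circ\phi$, with any $k$ of the ramification points of
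$\phi$, satisfies (\ref{free}) and (\ref{slope}).
\end{exam}

\section{Harder--Narasimhan slopes of normal bundles}\label{sec:HN}
In this section we prove the following dichotomy. The first bound in it does not
depend on $k$.

\begin{prop}\label{prop:dich}
Let $k\ge 0$, and let $w=(f,p_1,\dots,p_k)$ be a general point of a component of
$M_k$. Then
\begin{align*}
\Delta(N_f)<8g+3\qquad\text{or}\qquad \mu^+(N_f)\le\mu^+(f^{\ast}T_X)+k+5g .
\end{align*}
\end{prop}

\subsection{Second fundamental forms}\label{subsec:second}
Let $F\colon Y\to X$ be a morphism from a smooth variety, and
$\vV\subset F^{\ast}T_X$ a subbundle. It lifts $F$ to a morphism from $Y$ to a
Grassmann bundle of $T_X$. The differential of the lift sends $\ker dF$ to the
relative tangent bundle, so it gives a homomorphism
\begin{align*}
\sigma\colon\ker dF\to \mathcal{H}om(\vV,F^{\ast}T_X/\vV).
\end{align*}
For a tangent vector $y$ with $dF(y)=0$ and a local section $v$ of $\vV$, in local
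coordinates on $X$ we have
\begin{align}\label{sigma}
\sigma(y)(v)=\partial_y v \mod \vV .
\end{align}

Let $W$ be a dense open subset of a component of $M_k$ on which $R_f=R$, and let
$F\colon W\times C\to X$ be the universal map. The bundles $N_f$ form a quotient
bundle of $F^{\ast}T_X$. After shrinking $W$, their maximal destabilizing
subbundles $U\subset N_f$ form a subbundle. Let $\vV\subset F^{\ast}T_X$ be its
preimage.

Fix $w\in W$, and write $N=N_f$ and $Q=N/U$. The restriction $\widetilde{U}$ of
$\vV$ to $\{w\}\times C$ fits into an exact sequence
\begin{align}\label{Utilde}
0\to T_C(R)\to\widetilde{U}\to U\to 0,\qquad E/\widetilde{U}=Q .
\end{align}

A general line bundle $A$ of degree $g+1$ on $C$ is generated by two sections
$s_0,s_1$. Their Wronskian
\begin{align*}
\omega=s_0\,ds_1-s_1\,ds_0\in H^0(K\otimes A^2)
\end{align*}
is nonzero, and its divisor $Z$ has degree $4g$.

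\begin{lem}\label{lem:extend}
Take $\eta\in H^0(E^{\flat}\otimes A^{-1})$, and let $\overline{\eta}$ be its image
in $H^0(Q\otimes A^{-1}(-2R))$. Then the homomorphism
\begin{align*}
\omega\overline{\eta}\colon T_C(R)\to Q\otimes A
\end{align*}
extends to $\widetilde{U}$.
\end{lem}
\begin{proof}
For $t\in C$ put
\begin{align*}
\xi_t(z)=\bigl(s_0(t)s_1(z)-s_1(t)s_0(z)\bigr)\eta(z).
\end{align*}
This is an element of $A|_t\otimes H^0(E^{\flat})$. By Lemma~\ref{lem:Mk}, the
assignment $t\mapsto \xi_t$ is a homomorphism $A^{-1}\to T_wW\otimes\oO_C$. Since
$\xi_t(t)=0$, it takes values in the kernel of $dF$ along $\{w\}\times C$.
Composing it with the differential of the lift of $F$, we obtain a homomorphism
\begin{align*}
\sigma_{\eta}\colon\widetilde{U}\to Q\otimes A .
\end{align*}
For a local coordinate $z$ on $C$, the derivative $\partial_zF$ is a local
section of $\vV$. By (\ref{sigma}) and the equality of mixed partial derivatives,
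at the point $t$ we have
\begin{align*}
\sigma_{\eta}(\partial_zF)=(\partial_z\xi_t)(t)
=(s_0s_1'-s_1s_0')(t)\,\eta(t)\mod\widetilde{U}.
\end{align*}
So $\sigma_{\eta}$ agrees with $\omega\overline{\eta}$ on $T_C$, and hence on
$T_C(R)$.
\end{proof}

\subsection{Multiplication of sections}
The next lemma is of the type used in~\cite{GLP}.

\begin{lem}\label{lem:mult}
Let $L_1,L_2$ be line bundles on $C$, and let $V\subset H^0(L_1)$ be a base point
free subspace of codimension at most $b$. If $\deg L_2\ge 3g+b$, then
$V\otimes H^0(L_2)\to H^0(L_1\otimes L_2)$ is surjective.
\end{lem}
\begin{proof}
Let $M_V$ be the kernel of $V\otimes\oO_C\to L_1$. It suffices to show that
$H^1(M_V\otimes L_2)=0$. Otherwise Serre duality gives a line subbundle
$P\subset M_V^{\vee}$ with $\deg P\ge\deg L_2-2g+2$.

The quotient $G=M_V^{\vee}/P$ is globally generated of rank $\rho=\dim V-2$, and
$H^0(G^{\vee})\subset H^0(M_V)=0$. Dualizing $\rho$ general sections of $G$ gives
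\begin{align*}
0\to G^{\vee}\to\oO_C^{\oplus\rho}\to\tau\to 0,
\end{align*}
where $\tau$ is torsion of length $\deg G$. Taking sections, we find
$\rho\le\deg G$. Since $\dim V\ge\deg L_1+1-g-b$, we obtain
\begin{align*}
\deg P=\deg L_1-\deg G\le g+b+1 .
\end{align*}
Hence $\deg L_2\le 3g+b-1$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dich}}
We keep the notation of Subsection~\ref{subsec:second} and assume that
$\Delta(N)\ge 8g+3$. Then the last Harder--Narasimhan quotient of $N$ is a
quotient of $Q$. So we can choose a line subbundle $L'\subset U$ and a quotient
line bundle $Q\to L$ with
\begin{align*}
\deg L'\ge\mu^+(N)-g,\qquad \deg L\le\mu^-(N)+g .
\end{align*}
Put
\begin{align*}
L_1=L\otimes A^{-1}(-2R),\qquad L_2=L'\otimes L^{-1}\otimes A^{-1}\otimes K,
\end{align*}
and let $V\subset H^0(L_1)$ be the image of $H^0(E^{\flat}\otimes A^{-1})$.

We first check that Lemma~\ref{lem:mult} applies with $b=4g$.
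\begin{itemize}
\item The subsheaf $E\otimes A^{-1}(-2R)$ of $E^{\flat}\otimes A^{-1}$ is globally
generated by (\ref{free}), and it surjects onto $L_1$. So $V$ is base point free.
\item Let $N_0$ be the kernel of $N\to L$. A quotient bundle $G$ of $N_0$ gives a
quotient of $N$ which is an extension of $L$ by $G$. Hence
\begin{align*}
\deg G\ge(\rk G+1)\mu^-(N)-\deg L\ge \rk G\cdot\mu^-(N)-g,
\end{align*}
and $\mu^-(N_0)\ge\mu^-(E)-g$. By (\ref{free}) we get
$H^1(N_0\otimes A^{-1}(-2R))=0$, so $H^0(N\otimes A^{-1}(-2R))$ surjects onto
$H^0(L_1)$. By (\ref{flat}), the codimension of $V$ is at most
$h^1(T_C\otimes A^{-1})\le 4g$.
\item We have $\deg L_2\ge(\Delta(N)-2g)-(g+1)+(2g-2)\ge 7g$.
\end{itemize}
Therefore the multiplication map
\begin{align}\label{surj}
V\otimes H^0(L_2)\to H^0(L'\otimes K\otimes A^{-2}(-2R))
\end{align}
is surjective.

Now restrict the extension (\ref{Utilde}) to $L'$. By Serre duality its class is
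a linear form
\begin{align*}
\lambda\in H^1(L'^{-1}\otimes T_C(R))=H^0(L'\otimes K^2(-R))^{\vee}.
\end{align*}
For $v\in V$, Lemma~\ref{lem:extend} shows that the push-out of this extension
along $\omega v\colon T_C(R)\to L\otimes A$ splits. Dually,
\begin{align*}
\lambda(\omega v\psi)=0\qquad\text{for all } v\in V,\ \psi\in H^0(L_2).
\end{align*}
By the surjectivity of (\ref{surj}), the form $\lambda$ vanishes on
$H^0(L'\otimes K^2(-2R-Z))$. This says that the pull-back of the extension along
$L'(-R-Z)\to L'$ splits. We obtain a nonzero map
$L'(-R-Z)\to\widetilde{U}\subset E$, and so
\begin{align*}
\mu^+(N)-g-k-4g\le\deg L'(-R-Z)\le\mu^+(E).
\end{align*}
This is the second alternative. \qed

\subsection{The case of $(g,k)=(0,0)$}\label{subsec:00}
For $C=\PP^1$, the space $M_0$ parameterizes very free rational curves.
Proposition~\ref{prop:dich} says that $b_{\max}-b_{\min}\le 2$ or
$b_{\max}\le a_{\max}$. Since $N_f$ is a quotient of $f^{\ast}T_X$, we also have
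$b_{\min}\ge a_{\min}$. This proves Theorem~\ref{thm:two}.

The constant $2$ cannot be lowered. A conic in $\PP^3$ has
$f^{\ast}T_X=\oO(3)^{\oplus 2}\oplus\oO(2)$ and $N_f=\oO(4)\oplus\oO(2)$.

\section{Proof of Theorem~\ref{thm:crit}}\label{sec:proof}
In this section we remove the cusps. First we compute the limit of the conormal
bundle, and then we show that the possible limits are general.

Let $G$ be a vector bundle on $C$, let $p_1,\dots,p_k$ be distinct points, and
let $H_i\subset G|_{p_i}$ be hyperplanes. We write
\begin{align*}
G_H=\ker\Bigl(G\to\bigoplus_{i=1}^k G|_{p_i}/H_i\Bigr).
\end{align*}

\subsection{Limits of conormal bundles}
\begin{lem}\label{lem:limit}
Take $(f,p_1,\dots,p_k)\in M_k$ with $R_f=R$, and arbitrary hyperplanes
$H_i\subset N_f^{\vee}|_{p_i}$. There are a smooth pointed curve $(B,0)$, a
family of maps $f_{\epsilon}\colon C\to X$ for $\epsilon\in B$ with $f_0=f$, and a
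vector bundle $\kK$ on $B\times C$ satisfying the following.
\begin{itemize}
\item For $\epsilon\neq 0$, the map $f_{\epsilon}$ is an immersion and
$\kK_{\epsilon}\cong N_{f_{\epsilon}}^{\vee}$.
\item We have $\kK_0\cong(N_f^{\vee})_H$.
\end{itemize}
\end{lem}
\begin{proof}
Choose $v_i\in T_{f(p_i)}X$ whose image in $N_f|_{p_i}$ spans the annihilator of
$H_i$. By (\ref{vanish}) there is $\xi\in H^0(E)$ with $\xi'(p_i)=v_i$ for all
$i$. Since $\Mor(C,X)$ is smooth at $f$, there is a family
$F\colon B\times C\to X$ with tangent vector $\xi$.

Let $\epsilon,z$ be local coordinates at $(0,p_i)$, generating the maximal ideal
$\mathfrak{m}$. Then
\begin{align*}
\partial_zF=z f''(p_i)+\epsilon v_i \mod\mathfrak{m}^2 .
\end{align*}
The vectors $f''(p_i)$ and $v_i$ are linearly independent, so this zero of
$\partial_zF$ is isolated. After shrinking $B$, the points $(0,p_i)$ are the only
zeros.

Define $\kK$ to be the kernel of $F^{\ast}\Omega_X\to\Omega_{B\times C/B}$. Away
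from the points $(0,p_i)$ it is the family of conormal bundles. Near $(0,p_i)$,
choose a frame $e_1,\dots,e_n$ of $F^{\ast}T_X$ with $e_1=f''(p_i)$ and $e_2=v_i$
at this point. Write $\partial_zF=\sum u_je_j$. Then $u_1\equiv z$,
$u_2\equiv\epsilon$ and $u_j\equiv 0$ for $j\ge 3$, modulo $\mathfrak{m}^2$.

For $j\ge 3$ we can thus write $u_j=a_ju_1+b_ju_2$ with $a_j,b_j\in\mathfrak{m}$.
Replace $e_1$ by $e_1+\sum a_je_j$ and $e_2$ by $e_2+\sum b_je_j$, so that
$\partial_zF=u_1e_1+u_2e_2$. As $u_1,u_2$ is a regular sequence, $\kK$ is free with
basis
\begin{align*}
u_1e_2^{\vee}-u_2e_1^{\vee},\quad e_3^{\vee},\ \dots,\ e_n^{\vee}.
\end{align*}
On $\epsilon=0$, the function $u_1$ is a local parameter and $u_2/u_1$ is regular.
There $N_f^{\vee}$ has the basis
\begin{align*}
e_2^{\vee}-(u_2/u_1)e_1^{\vee},\quad e_3^{\vee},\ \dots,\ e_n^{\vee}.
\end{align*}
Comparing the two bases, $\kK_0$ consists of the sections of $N_f^{\vee}$ whose
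value at $p_i$ annihilates $v_i$.
\end{proof}

\subsection{General elementary modifications}
\begin{lem}\label{lem:modif}
Let $G$ be a bundle of rank $r\ge 2$ with $\Delta(G)<8g+3$, and let
$p_1,\dots,p_k$ be distinct points with $k\ge r^2(10g+1)$. Then every nonempty
open substack of $\Bun_{r,\deg G-k}(C)$ contains $G_H\otimes L$ for some
hyperplanes $H_i$ and some $L\in\Pic^0(C)$.
\end{lem}
\begin{proof}
Let $\Phi_0$ be the space of traceless homomorphisms $G\to G\otimes K$. If a
nonzero element vanishes on a divisor $D$, then $\deg D\le\Delta(G)+2g-2$, so
$\deg D\le 10g$. It follows that
\begin{align*}
\dim\Phi_0\le(r^2-1)(10g+1).
\end{align*}

We choose the $H_i$ in turn, and let $\Phi_i\subset\Phi_0$ be the subspace of
elements preserving $H_1,\dots,H_i$. If some element of $\Phi_{i-1}$ is nonzero at
$p_i$, then it is not scalar there, and we choose $H_i$ so that
$\Phi_i\neq\Phi_{i-1}$. Otherwise we choose $H_i$ arbitrarily. The second case
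occurs at least $k-\dim\Phi_0\ge 10g+1$ times, and every element of $\Phi_k$
vanishes at all those points. Hence $\Phi_k=0$.

We claim that the Kodaira--Spencer map of the family $G_H\otimes L$ is surjective
at this $H$ and $L=\oO_C$. By Serre duality, it suffices to show that any
$\varphi\colon G_H\to G_H\otimes K$ annihilating its image is zero. The
directions along $\Pic^0(C)$ show that $\varphi$ is traceless.

Near $p_i$, take a coordinate $z$ and a frame $e_1,\dots,e_r$ of $G$ such that
$ze_1,e_2,\dots,e_r$ is a frame of $G_H$. For $j\ge 2$, consider the deformation
$e_j\mapsto e_j+\epsilon e_1$ of $H_i$. Its class in $H^1(\End G_H)$ is represented
by the principal part at $p_i$ which sends $e_j$ to $z^{-1}(ze_1)$ and kills the
other frame vectors. Its residue pairing with $\varphi$ is, up to sign, the value
at $p_i$ of the coefficient of $e_j$ in $\varphi(ze_1)$.

These values vanish, so $\varphi(ze_1)\in zG\otimes K$. Thus $\varphi$ extends to
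a map $G\to G\otimes K$. It preserves $G_H$, and hence each $H_i$. So
$\varphi\in\Phi_k=0$, which proves the claim.

The classifying morphism of the family is therefore smooth at one point. Its
image contains a nonempty open substack, and the stack of bundles is irreducible.
\end{proof}

\subsection{Conclusion of the proof}
By (\ref{free}), the map $f$ is a smooth point of $\Mor(C,X)$. Let $M$ be the
component containing it. A general member of $M$ satisfies (\ref{free}). So its
pull-back of $T_X$ has no $H^1$ after twisting down by any divisor of degree two,
and it is an embedding since $n\ge 3$. (cf.~\cite[II.1.8]{Ko1}.)

Replace $(f,p_1,\dots,p_k)$ by a general point of its component of $M_k$. The new
map still lies in $M$ and satisfies (\ref{slope}), and now $R_f=R$. As $k\ge 2$, we
have
\begin{align*}
\mu(N_f)=\frac{\deg f^{\ast}T_X+2g-2-k}{n-1}
\ge\frac{\deg f^{\ast}T_X}{n-1}-k\ge\mu^+(f^{\ast}T_X)+k+5g .
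\end{align*}
So the second alternative of Proposition~\ref{prop:dich} forces $N_f$ to be
semistable. In either case $\Delta(N_f)<8g+3$.

Let $\uU$ be a nonempty open substack as in Definition~\ref{def:general}. By
Lemma~\ref{lem:modif} for $G=N_f^{\vee}$, there are $H$ and $L$ such that
$((N_f^{\vee})_H)^{\vee}\otimes L$ lies in $\uU$. Take the family of
Lemma~\ref{lem:limit} for this $H$. For general $\epsilon$, the map $f_{\epsilon}$
is an immersion in $M$, and $N_{f_{\epsilon}}\otimes L$ lies in $\uU$. \qed

\section{Curves on rationally connected manifolds}\label{sec:RC}
In this section we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:ray}. The
main task is to construct maps satisfying (\ref{free}) and (\ref{slope}) in a
prescribed class.

\subsection{Restricted tangent bundles}
Let $\fF\subset T_X$ be a subsheaf of rank $u>0$. Let $f\colon C\to X$ be a map of
class $\alpha$ whose image meets the open set where $\fF$ is a subbundle. The map
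$\det\fF\to\bigwedge^uT_X$ pulls back to a nonzero map from $f^{\ast}\det\fF$ to the
determinant of a rank $u$ subbundle of $f^{\ast}T_X$. Hence
\begin{align}\label{restrict}
c_1(\fF)\cdot\alpha/u\le\mu^+(f^{\ast}T_X).
\end{align}
Deformations of a free curve cover a dense open subset of $X$, so
$\mu^+_{\beta}(T_X)$ is finite for $\beta\in S(X)$. It is clearly subadditive and
positively homogeneous in $\beta$. Two free curves through a common point can be
smoothed to a free curve, so $S(X)$ is a semigroup.

The following partial converse of (\ref{restrict}) is the Grauert--M\"ulich theorem
of~\cite{PRT}, \cite{LR}. We include the short proof.

\begin{lem}\label{lem:GM}
Let $M$ be a component of the space of free maps $\PP^1\to X$, of class $\beta$.
Suppose that the general fiber of $F\colon M\times\PP^1\to X$ is irreducible. Then
a general $h\in M$ satisfies
\begin{align*}
\mu^+(h^{\ast}T_X)\le\mu^+_{\beta}(T_X)+n-1 .
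\end{align*}
If $\mu^+_{\beta}(T_X)=-K_X\cdot\beta/n$, then $\Delta(h^{\ast}T_X)\le n-1$.
\end{lem}
\begin{proof}
Shrink $M$ so that the splitting type of $h^{\ast}T_X$ is constant. Let $U$ be the
first step of the Harder--Narasimhan filtration after which the slope drops by at
least two. If there is none, put $U=h^{\ast}T_X$. Then $\Delta(U)\le n-1$.

The morphism $F$ is smooth. On $\{h\}\times\PP^1$, the bundle $\ker dF$ is an
extension of $T_{\PP^1}$ by the kernel of $H^0(h^{\ast}T_X)\otimes\oO\to h^{\ast}T_X$.
This kernel is a sum of copies of $\oO(-1)$. All summands of
$\mathcal{H}om(U,h^{\ast}T_X/U)$ have degree at most $-2$. So the second fundamental
form of Subsection~\ref{subsec:second} vanishes for the subbundle formed by the
$U$.

This subbundle is therefore constant along a general fiber of $F$, and generically
equals $F^{\ast}\fF$ for a saturated subsheaf $\fF\subset T_X$. A general $h$ avoids
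the locus of codimension at least two where $\fF$ is not a subbundle. Hence
$U=h^{\ast}\fF$ and $\mu(U)\le\mu^+_{\beta}(T_X)$, which gives the first assertion.
Under the hypothesis of the second, this inequality forces $U=h^{\ast}T_X$.
\end{proof}

To obtain irreducible fibers we use a theorem of Koll\'ar.

\begin{thm}[\cite{Ko2}, \cite{Ko3}]\label{thm:Kollar}
Let $X$ be rationally connected and $x_0\in X$. There are a smooth irreducible
variety $W$ and a dominant morphism $\Psi\colon W\times\PP^1\to X$ with irreducible
general fiber, such that every $\Psi_w$ is very free and $\Psi_w(0)=x_0$.
\end{thm}

\begin{lem}\label{lem:good}
Let $X$ be rationally connected. There is $\beta_1\in S(X)$ such that for every
$\beta\in S(X)$, some component of free maps of class $\beta+\beta_1$ satisfies the
hypothesis of Lemma~\ref{lem:GM}.
\end{lem}
\begin{proof}
Since $S(X)$ is countable, we can choose $x_0$ lying on a free curve $h_{\beta}$ of
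each class $\beta\in S(X)$. Let $\beta_1$ be the class of the curves $\Psi_w$ in
Theorem~\ref{thm:Kollar}.

Attach $h_{\beta}$ to $\Psi_w$ at $x_0$, and mark a point $t\neq 0$ on $\Psi_w$. This
gives a morphism from $W\times(\PP^1\setminus\{0\})$ to the stack of one-pointed
genus zero stable maps. Its image lies in the open substack where the pull-back
of $T_X$ is globally generated. This substack is smooth, and maps with irreducible
domain are dense in it. Let $\mM$ be its connected component containing the image.

Let $X'$ be the normalization of $X$ in the algebraic closure of $\CC(X)$ in the
function field of $\mM$. Since $\mM$ is normal, its evaluation map factors through
$X'$, and hence so does $\Psi$ on $W\times(\PP^1\setminus\{0\})$. The general fiber
of $\Psi$ is irreducible, so $X'=X$. Thus the evaluation map of $\mM$ has
irreducible general fiber.

Let $M$ be the component of free maps corresponding to $\mM$. Then $M\times\PP^1$
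is a $\mathrm{PGL}_2$-torsor over a dense open substack of $\mM$, and the lemma
follows.
\end{proof}

\subsection{Attaching a rational curve}
\begin{lem}\label{lem:glue}
Let $f_1\colon C\to X$ be a map with $df_1=0$ on a reduced divisor $R$ of degree
$k$. Suppose that $\mu^-(f_1^{\ast}T_X)\ge m$ for an integer $m\ge 2k+2g-1$. Let $h$
be a free rational curve with $h(0)=f_1(q)$, where $q\notin R$. Then there is a map
$f\colon C\to X$ of class $[f_1]+[h]$ with $df=0$ on $R$ and
\begin{align*}
\mu^-(f^{\ast}T_X)\ge m-g,\qquad
\mu^+(f^{\ast}T_X)\le\mu^+(f_1^{\ast}T_X)+\mu^+(h^{\ast}T_X)+g+1 .
\end{align*}
\end{lem}
\begin{proof}
Blow up $C\times\mathbb{A}^1$ at $(q,0)$, with exceptional curve $P$. The central
fiber $C\cup P$ maps to $X$ by $f_1$ and $h$. Let $T$ be the pull-back of $T_X$ to
$C\cup P$.

Since $h$ is free, $H^1(P,h^{\ast}T_X(-1))=0$. So for a line bundle $L$ pulled back
from $C$, the group $H^1(T\otimes L^{-1})$ vanishes as soon as
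$H^1(C,f_1^{\ast}T_X\otimes L^{-1})$ does. This holds when $\deg L\le m-2g+1$.

Taking $L=\oO_C(2R)$, we see that the map deforms to the nearby fibers with its
restriction to $2R$ fixed~\cite[II.1.7]{Ko1}. Let $f\colon C\to X$ be a general
such deformation. It has $df=0$ on $R$.

Next take $\deg L=m-2g+1$. By semicontinuity $H^1(f^{\ast}T_X\otimes L^{-1})=0$. So
every quotient of $f^{\ast}T_X\otimes L^{-1}$ has nonnegative Euler characteristic,
and $\mu^-(f^{\ast}T_X)\ge m-g$.

Finally put $e_1=\lfloor\mu^+(f_1^{\ast}T_X)\rfloor+1$ and $e_2=\mu^+(h^{\ast}T_X)+1$,
and take $\deg L=e_1+e_2$. The line bundle $L^{-1}(e_2P)$ on the blow-up has degree
$-e_1$ on $C$ and $-e_2$ on $P$. So $T\otimes L^{-1}(e_2P)$ has no sections, and
$H^0(f^{\ast}T_X\otimes L^{-1})=0$ by semicontinuity. Every subbundle of
$f^{\ast}T_X\otimes L^{-1}$ then has nonpositive Euler characteristic. Hence
$\mu^+(f^{\ast}T_X)\le e_1+e_2+g-1$.
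\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} (i)}\label{subsec:i}
Put
\begin{align}\label{km}
k=(n-1)^2(10g+1),\qquad m=3k+5g+1 .
\end{align}
A general pencil in a very ample linear system of degree $m$ gives a simply
branched cover $\phi\colon C\to\PP^1$. It has $2m+2g-2\ge k$ ramification points.
Let $R$ consist of $k$ of them.

Fix a component of very free rational curves on $X$. Let $\beta_2$ be its class,
and let $a=\mu^+(h_0^{\ast}T_X)$ for a general member $h_0$. With $\beta_1$ as in
Lemma~\ref{lem:good}, put
\begin{align*}
\beta_0=\beta_1+m\beta_2,\qquad c=\mu^+_{\beta_1}(T_X)+ma+n+2k+6g .
\end{align*}

Take $\beta\in S(X)$. By Lemmas~\ref{lem:good} and~\ref{lem:GM}, a dense open subset
of $X$ is covered by free curves $h$ of class $\beta+\beta_1$ with
\begin{align*}
\mu^+(h^{\ast}T_X)\le\mu^+_{\beta}(T_X)+\mu^+_{\beta_1}(T_X)+n-1 .
\end{align*}
A general $h_0$ meets this open subset. So we may apply Lemma~\ref{lem:glue} to
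$f_1=h_0\circ\phi$ and one of the curves $h$. We obtain $f$ of class $\beta+\beta_0$
with $df=0$ on $R$, satisfying (\ref{free}) and
\begin{align*}
\mu^+(f^{\ast}T_X)\le\mu^+_{\beta}(T_X)+c-2k-5g .
\end{align*}
Since $-K_X\cdot\beta_0>0$, the assumption on $\beta$ implies (\ref{slope}). The
result follows from Theorem~\ref{thm:crit} and Lemma~\ref{lem:conseq}. \qed

\subsection{Proof of Theorem~\ref{thm:main} (ii)}
Put $r=n-1$, $D=-K_X\cdot\alpha$, $b=(D+2g-2)/r$ and $s=s_g(\alpha)$. Then
$s=\lfloor b\rfloor+1-g$, and $s\ge 1$ implies $D>0$.

Take a family of maps over a smooth base whose $s$-point evaluation map is
dominant. Let $f\colon C'\to X$ be a general member and $q_1,\dots,q_s\in C'$ general
points. The evaluation map has surjective differential there, so
$H^0(N_f)\to\bigoplus N_f|_{q_i}$ is surjective. Thus
$N_f(-q_1-\cdots-q_{s-1})$ is generically generated by global sections, and
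\begin{align*}
\mu^-(N_f)\ge s-1>b-g-1 .
\end{align*}
Since $\deg N_f\le rb$, we obtain
\begin{align*}
\mu^+(N_f)&\le b+(r-1)(g+1)\le D/r+r(g+1),\\
\deg T_{C'}(R_f)&=D-\deg N_f\le r(g+1)+2 .
\end{align*}
By (\ref{normal}), $\mu^+(f^{\ast}T_X)$ is at most the larger of these two bounds,
and so at most $D/r+n(g+1)+1$. A general member passes through a general point of
$X$, so (\ref{restrict}) applies to any given $\fF$. \qed

\subsection{Proof of Corollary~\ref{cor:ray}}
Choose $\gamma_1,\dots,\gamma_l\in S(X)$ which generate $\Lambda$ and span a cone
containing $\beta$ in its interior. Then $j\beta=\sum c_i\gamma_i$ for some positive
integers $j$ and $c_i$. For $\delta\in\Lambda$, dividing $m$ by $j$ with remainder
shows that $m\beta+\delta$ is a positive integral combination of the $\gamma_i$ for
$m\gg 0$. So it lies in $S(X)$.

Take $\delta=\gamma-\beta_0$, and fix $m_0$ with $m_0\beta+\delta\in S(X)$. By
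subadditivity, for $m\ge m_0$ we have
\begin{align*}
\mu^+_{m\beta+\delta}(T_X)\le(m-m_0)\mu^+_{\beta}(T_X)+\mu^+_{m_0\beta+\delta}(T_X).
\end{align*}
In case (i), the class $m\beta+\delta$ therefore satisfies the assumption of
Theorem~\ref{thm:main}~(i) for $m\gg 0$.

In case (ii), fix $\fF$ with $c_1(\fF)\cdot\beta/\rk\fF>-K_X\cdot\beta/(n-1)$. For
$m\gg0$ we have $s_g(m\beta+\gamma)\ge 1$, and the slope of $\fF$ with respect to
$m\beta+\gamma$ exceeds the bound in Theorem~\ref{thm:main}~(ii). \qed

\section{Curves on Fano manifolds}\label{sec:Fano}
In this section we prove Theorem~\ref{thm:Fano} and state two problems that our
method leaves open.

\subsection{Fano manifolds of Picard number one}
Fano manifolds are rationally connected. (cf.~\cite[V.2]{Ko1}.) If the Picard
number is one, then $\Lambda=\mathbb{Z}\beta$ for a class $\beta$ of positive degree.
If $T_X$ is semistable, then
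\begin{align*}
\mu^+_{\beta}(T_X)=\frac{-K_X\cdot\beta}{n}<\frac{-K_X\cdot\beta}{n-1}.
\end{align*}
So Theorem~\ref{thm:Fano}~(i) follows from Corollary~\ref{cor:ray}~(i). The tangent
bundle of a K\"ahler--Einstein manifold is semistable by the theorem of
Kobayashi--L\"ubke~\cite{Kob}.

\begin{exam}
Some hypothesis on $T_X$ is needed. Kanemitsu~\cite{Kan} shows that the
horospherical Fano manifold of type $(B_4,\omega_3,\omega_4)$ has unstable tangent
bundle. It has Picard number one, dimension $14$ and index $6$, and $T_X$ has a
subsheaf of rank $2$ whose determinant is the ample generator. Since $1/2>6/13$,
Corollary~\ref{cor:ray}~(ii) shows that in each genus interpolation fails for all
classes in $\Lambda$ of large degree.
\end{exam}

\subsection{Homogeneous spaces}
We prove Theorem~\ref{thm:Fano}~(ii). Let $X=G/P$ have Picard number one. Let
$\ell$ be the class of a line, and put $i=-K_X\cdot\ell\le n+1$. Every rational curve
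on $X$ is free, and $T_X$ is semistable since $X$ is K\"ahler--Einstein.

For a component $M$ of the space of nonconstant maps $\PP^1\to X$, the map
$M\times\PP^1\to X$ is $G$-equivariant. As $P$ is connected, its fibers are smooth
and connected. By Lemma~\ref{lem:GM}, for every $d\ge 1$ there is a rational curve
$h$ of class $d\ell$ through any given point such that
\begin{align}\label{homog}
\frac{di}{n}-(n-1)\le\mu^-(h^{\ast}T_X)\le\mu^+(h^{\ast}T_X)\le\frac{di}{n}+(n-1).
\end{align}
For $d_0=\lceil n^2/i\rceil$, such a curve $h_0$ is very free.

Let $k$, $m$ and $\phi$ be as in Subsection~\ref{subsec:i}, and suppose that
$di\ge 4(10g+1)n^5$. By (\ref{km}) we have $k\ge 5g+2$ and $m\le 4k$. Hence
$md_0i\le 4k(n^2+n+1)<di$.

Apply Lemma~\ref{lem:glue} to $h_0\circ\phi$ and a curve of class $(d-md_0)\ell$
satisfying (\ref{homog}). We obtain a point of $M_k$ of class $d\ell$ with
\begin{align*}
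\mu^+(f^{\ast}T_X)\le\frac{di}{n}+(m+1)(n-1)+g+1 .
\end{align*}
The condition (\ref{slope}) holds because
\begin{align*}
(m+1)(n-1)+2k+6g+1\le(3k+5g+2)n\le 4kn\le\frac{di}{n(n-1)} .
\end{align*}
The result follows from Theorem~\ref{thm:crit}. \qed

\subsection{Other components and the borderline case}
Proposition~\ref{prop:dich} with $k=0$ applies to every sufficiently free family.
Theorem~\ref{thm:crit} applies only when the family contains suitable maps with
cusps.

\begin{prob}
Suppose that a component of $\Mor(C,X)$ contains a map satisfying (\ref{free}) and
(\ref{slope}) for a large $k$. Must it have general normal bundle, with no
assumption on cusps?
\end{prob}

\begin{prob}
Which classes $m\beta+\gamma$ interpolate when
$\mu^+_{\beta}(T_X)=-K_X\cdot\beta/(n-1)$?
\end{prob}

\noindent 2020 Mathematics Subject Classification. 14H60 (Primary); 14M22, 14J45 (Secondary)

\end{document}
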